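# The Sorting Buffer Problem has a PTAS for Almost All Buffer Sizes, but No Constant-Factor Approximation in General Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the offline sorting buffer problem, a sequence of colored items is reordered by means of a buffer of size $k$ so as to minimize the total cost of color changes. The problem is NP-hard already when all changes cost the same. We study how well it can be approximated.

If the cost of a change depends only on the new color, we give a randomized polynomial-time $(1+\epsilon)$-approximation algorithm that uses $o(k)$ extra buffer space. For every input sequence and all but a vanishing fraction of the buffer sizes, no extra space is needed. If the costs form a metric, we show that the problem is hard to approximate within a factor $\Omega(\log\log k)$, even with a buffer of size $k\cdot2^{(\log k)^{1-\epsilon}}$, unless NP has randomized quasi-polynomial-time algorithms.

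## 1 Introduction

An instance of the *sorting buffer* problem consists of a sequence of colored items $1,\dots,n$ and a buffer size $k\le n$. In step $t$, item $t$ enters the buffer. A server may then change its color any number of times, and it removes all buffered items of each color that it takes. At most $k-1$ items may remain after a step, and none after the last step. Equivalently, a schedule is an ordering of the items in which item $j$ has position at least $j-k+1$. We write $\mathrm{Opt}_k$ for the minimum cost of a schedule.

Three cost models are common. With *uniform* costs every change costs 1. With *non-uniform* costs a change to color $c$ costs $w_c>0$. With *metric* costs the colors are points of a metric space and the server pays the distance it travels.

### 1.1 Previous work

The problem is due to Räcke, Sohler and Westermann [20]. Chan, Megow, van Stee and Sitters [6] and Asahiro, Kawahara and Miyano [2] proved it NP-hard for uniform costs. The paper [6] also gives an $O(1/\epsilon)$-approximation with buffer size $(2+\epsilon)k$. It asks what can be done with buffer size $(1+\epsilon)k$, whether a constant factor is possible without extra space, and whether the problem is APX-hard.

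Avigdor-Elgrabli and Rabani [3] obtained a constant factor for uniform costs. Im and Moseley [14, 15] improved the constant. For non-uniform costs they reached a ratio of $O(\log\log\log kW)$, where $W$ is the ratio of the extreme costs.

For metrics on $N$ points, ratios of $O(\log^2k\log N)$ and then $O(\log k\log N)$ follow from online algorithms [9, 8]. Barman, Chawla and Umboh [4] gave a 9-approximation on trees with buffer size $4k+1$, and hence an $O(\log N)$-approximation on all metrics with that buffer. We know of no published inapproximability result beyond the one inherited from the traveling salesman problem.

### 1.2 Our results

For non-uniform costs we give a polynomial-time approximation scheme (PTAS) with $o(k)$ extra space (Theorem 9). It yields a PTAS without extra space for almost all buffer sizes (Corollary 10), in the spirit of Young's loose competitiveness [22]. We do not obtain a PTAS for every $k$. The algorithm is a dynamic program whose state is a small random sample of the buffer usage to which it has committed itself. Each sample is drawn after the corresponding decision, as in an approximate counter [18], so the program cannot fit its decision to the sample.

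For metric costs we rule out every constant factor, even with a much larger buffer (Theorem 1). The reduction lets one family of paths solve a Set Cover instance on many length scales at once. This idea comes from the work of Chuzhoy, Gupta, Naor and Sinha on priority Steiner trees [7]. Nested time windows like ours appear in the algorithm of Bosman and Olver for inventory routing [5]. We also use coarse differentiation [16] and the catalytic evaluation of polynomials by Cook and Mertz [11], in the form given by Goldreich [13].

**Organization.** Section 2 contains the hardness result. Section 3 reduces the problem with non-uniform costs to a packing problem, which Section 4 solves. Section 5 lists open problems. The notation of Section 2 is local to that section.

## 2 Complexity

**Theorem 1.** *For every $\epsilon\in(0,1)$ there is a $\gamma>0$ such that the following holds unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\mathrm{polylog}\,n})$. No polynomial-time algorithm finds, for all large instances with metric costs, a schedule with buffer size $k\cdot 2^{(\log k)^{1-\epsilon}}$ and cost at most $\gamma\log\log n\cdot\mathrm{Opt}_k$.*

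We reduce from Set Cover. An instance $(U,\mathcal S)$ is *$m$-bounded* if every set has at most $m$ elements and every element lies in between 1 and $m$ sets. Let $\kappa$ be the size of a smallest cover. The first lemma is the reduction of Lund and Yannakakis [17] with small parameters.

**Lemma 2.** *A 3SAT formula of size $n$ can be transformed in time $2^{\mathrm{polylog}\,n}$ into a $\mathrm{polylog}(n)$-bounded instance and a number $\kappa_0$, such that $\kappa\le\kappa_0$ if the formula is satisfiable and $\kappa\ge\frac14\kappa_0\log\log n$ otherwise.*

**Proof.** The PCP theorem and parallel repetition [1, 12, 21] give, in time $n^{O(r)}$, a bipartite graph with left degree $3^r$ and right degree $5^r$. Left vertices have $7^r$ labels, right vertices have $2^r$ labels, and each edge $uv$ has a map $\pi_{uv}$ from left to right labels. If the formula is satisfiable, some labeling respects all maps. Otherwise every labeling respects at most a fraction $2^{-\Omega(r)}$ of them.

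Replace each left vertex by $3^r$ copies and each right vertex by $5^r$ copies. This preserves both properties and makes the graph $15^r$-regular, with $\nu$ vertices on each side. Let $g=\lceil\log\log n\rceil$ and take $r=O(\log g)$ so that the fraction above is less than $1/(2g^2)$.

Let $|W|=2^gg(r+2)$. Choose a set $C_b\subseteq W$ for each right label $b$, such that any cover of $W$ by at most $g$ of these sets and their complements contains a complementary pair. Random sets work by a union bound, and we find such sets by exhaustive search.

The elements are the pairs $(uv,x)$ with $x\in W$. A left vertex $u$ with label $a$ gives the set of all $(uv,x)$ with $x\in C_{\pi_{uv}(a)}$. A right vertex $v$ with label $b$ gives the set of all $(uv,x)$ with $x\notin C_b$. A perfect labeling is a cover of size $\kappa_0=2\nu$.

In a cover of size at most $g\nu/2$, at least half of the edges see at most $g$ chosen labels, and hence a consistent pair. Picking one chosen label per vertex at random then respects a fraction $1/(2g^2)$ of the edges in expectation. So the formula is satisfiable. □

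**Lemma 3.** *Given an $m$-bounded instance and an integer $\alpha\ge1$, one can construct in randomized time $(2\alpha)^Z$, with $Z=\mathrm{poly}(m,\log|\mathcal S|)$, an instance with metric costs and a number $T$ such that $\mathrm{Opt}_k\le4\kappa T$ and, with probability at least $1/2$, $\mathrm{Opt}_{\alpha k}\ge\kappa T/48$.*

Theorem 1 follows from the two lemmas. Take $\alpha=2^A$ with $A=\lceil(2Z)^{1/\epsilon}\rceil$. Then $\log k\le2ZA\le A^{1+\epsilon}$, so $2^{(\log k)^{1-\epsilon}}\le\alpha$. The instance has quasi-polynomial size, so the double logarithm of the size grows only by a factor that depends on $\epsilon$.

It remains to prove Lemma 3. We build a graph in which every set is a direction, and we place requests on many scales. Straight paths in the directions of a cover serve all scales together. Conversely, every walk is almost straight on some scale, and there it has to solve Set Cover.

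### 2.1 Covering by segments

Split $U$ greedily into $B\le m^2$ nonempty *layers* so that no set has two elements in one layer. Then $|U|\le B\kappa$. Let $d=\lceil\log_2|\mathcal S|\rceil+1$ and give the sets distinct directions $v_S\in\{0,1\}^d$. Let $s=8B^2m$ and let $p$ be a prime with $4ds\le p\le8ds$.

Choose a map $\chi:[s]\times\mathbb Z_p^d\to[B]$ uniformly at random. For a multiple $N$ of $p$, define a set system $\mathcal L_N$ as follows.

- Its *points* are the triples $(a,y,e)\in[s]\times\mathbb Z_N^d\times U$ such that $e$ is in layer $\chi(a,y\bmod p)$.
- The *segment* $(S,y_0)$ consists of all points $(a,y_0+av_S,e)$ with $e\in S$.

**Lemma 4.** *With probability at least $1/2$, for all $N$, every cover of $\mathcal L_N$ has at least $\kappa N^d/2$ segments.*

**Proof.** Let $Q=[s]\times\{s,\dots,p-1\}^d$, so $|Q|\ge\frac34sp^d$. The segment $(S,y_0)$ *passes* the positions $(a,y_0+av_S)$. A segment that passes a position of $Q$ has $y_0\in\{0,\dots,p-1\}^d$. By periodicity it suffices to show that $\kappa p^d/2$ such segments are needed for the points over $Q$.

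Given a choice of these segments, let $Z_e\subseteq Q$ be the set of positions passed by no chosen segment of a set containing $e$. For each $e$ there are at most $2^{mp^d}$ possible sets $Z_e$. If $|Z_e|\ge2Bmp^d$, then $\chi$ avoids the layer of $e$ on $Z_e$ with probability at most $\exp(-2mp^d)$. Also $|U|\le B2^d<p^d$. So with probability at least $1/2$, every cover has $|Z_e|<2Bmp^d$ for all $e$.

At each position, the number of chosen segments passing it plus the number of sets $Z_e$ containing it is at least $\kappa$. Summing over $Q$, a cover by $x$ segments satisfies
$$sx+2Bmp^d|U|\ \ge\ \tfrac34\kappa sp^d .$$
The second term is at most $\kappa sp^d/4$, so $x\ge\kappa p^d/2$. □

### 2.2 The instance

Let $\mathbb F=\mathbb F_{p^2}$, $r=2dp$ and $h=4rp+1$. The next lemma lets a path compute a function of its direction, using registers whose initial content is arbitrary.

**Lemma 5.** *For every function $f:\mathbb F_p^{2d}\to\mathbb F^D$ there are permutations $\Psi_{\tau,x}$, for $1\le\tau<h$ and $x\in\mathbb F_p^d$, of the space $\mathbb F^{(h-1)d}\times\mathbb F^D$ of scratch and output values, with the following properties. Apply $\Psi_{1,x_1},\dots,\Psi_{h-1,x_{h-1}}$ in this order to any initial value.*

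*(a) If $x_\tau=x+\tau v$ for all $\tau$, then the scratch is restored and $f(x,v)$ is added to the output.*

*(b) If the scratch is restored, then the $x_\tau$ form an arithmetic progression.*

**Proof.** For each $\tau\le h-3$ keep a scratch register to which three consecutive permutations add $x_\tau$, $-2x_{\tau+1}$ and $x_{\tau+2}$. This gives (b), and these registers are restored in case (a).

Write $f$ as a polynomial map of degree less than $r$, and take distinct nonzero $\beta_1,\dots,\beta_r\in\mathbb F$. Interpolation gives $\lambda_j\in\mathbb F$ with $\sum_j\lambda_jf(w+\beta_jY)=f(w)$ for all $w,Y\in\mathbb F^{2d}$.

Let $Y$ be the remaining scratch register. In case (a), $w=(x,v)$ is a linear function of $x_\tau$ and $x_{\tau+1}$. So two consecutive permutations can add $\pm w$ to $Y$. For each $j$ use four permutations to multiply $Y$ by $\beta_j$, add $w$, add $\lambda_jf(Y)$ to the output, subtract $w$, and divide by $\beta_j$. Each operation is invertible for all values of the $x_\tau$. □

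**Labels.** Set
$$q=32ds^3,\qquad\rho=(s+1)hq,\qquad L=(d+1)\rho^3,\qquad R=32\alpha LsB .$$
Give the pairs $(y,e)\in\mathbb F_p^d\times U$ distinct nonzero names $\langle y,e\rangle\in\mathbb F^d$. For $a\in[s]$ let $F_a(y,v)=\langle y,e\rangle$ if $v=v_S$ and $S$ has the element $e$ in layer $\chi(a,y)$. Otherwise let $F_a(y,v)=0$.

A *label* consists of registers $z_1,\dots,z_s\in\mathbb F^d$, a separate scratch space for each *step* $a=0,\dots,s$, and a *copy index* in $[R]$. Step $a$ is given by Lemma 5 for the function that adds $-F_a(x,v)$ to $z_a$ and $F_{a+1}(x+v,v)$ to $z_{a+1}$. Terms with index $0$ or $s+1$ are omitted. The copy index is never changed.

**The graph.** For each *level* $i=1,\dots,L$ define
$$b_i=\rho^{L-i},\qquad c_i=qb_i,\qquad u_i=hc_i,\qquad P_i=(s+1)u_i=\rho b_i .$$
Let $P=P_1$ and $N=pu_1$. The vertices are the tuples $(t,X,g_1,\dots,g_L)$ with *height* $t\in\{0,\dots,P\}$, $X\in\mathbb Z_N^d$ and labels $g_i$. In addition, a root of height $-1$ is adjacent to all vertices of height 0.

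On level $i$ the heights are divided into *periods* of length $P_i$. Counted from the start of a period, height $au_i$ is *stop* $a$, for $a\in[s]$. Height $au_i+\tau c_i$ is *wall* $\tau$ of step $a$, for $0\le a\le s$ and $1\le\tau<h$.

For $t<P$ and $v\in\{0,1\}^d$, an undirected edge of length 1 joins $(t,X,g)$ to $(t+1,X+v,g')$. If $t$ is wall $\tau$ of step $a$ on level $i$, then $g'_i=\Psi_{\tau,x}(g_i)$, using the permutation of step $a$ and the *reading* $x=\lfloor X/c_i\rfloor\bmod p$. Otherwise $g_i'=g_i$. We use the shortest-path metric of this graph.

**Requests.** Call the vertices of height 0 *days*. Let $\Omega$ be their number and let $T=P\Omega$. The *track* of a day and a set $S$ is the path from that day that always goes up in direction $v_S$.

A *window* of level $i$ is a class of days $(0,X_0,g)$ that agree in $X_0\bmod u_i$ and in $g_i,\dots,g_L$. Its *requests* are the vertices $(t,X,g')$ such that

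- $t$ is a stop of level $i$, say stop $a$, and $X\equiv X_0\pmod{u_i}$;
- $g'_j=g_j$ for $j>i$;
- $g'_i$ is $g_i$ with $\langle y,e\rangle$ added to $z_a$, where $y=\lfloor X/c_i\rfloor\bmod p$ and $e$ is any element of layer $\chi(a,y)$.

The labels $g'_j$ with $j<i$ are arbitrary. Fixing them and the period gives a *sheet* of the window. Adding $u_iY$ to $X$ adds $hY\equiv Y\pmod p$ to $y$. Hence the requests of a sheet form a copy of the points of $\mathcal L_{N/u_i}$. Level $i$ has $(T/P_i)(u_i/N)^d$ sheets in total.

**Lemma 6.** *A request with element $e$ lies, for each $S\ni e$, on the track of $S$ and some day of its window.*

**Proof.** Along a track, the readings of each level form an arithmetic progression with difference $v_S$. By Lemma 5(a), each label has its initial value after every period of its level. At stop $a$ it differs from this value only by $F_a(y,v_S)$ in $z_a$. The height $t$ of the request is a multiple of $P_j$ for all $j>i$. So the tracks of the window with $X_0=X-tv_S$ reach the right values of $X,g_i',\dots,g'_L$. They permute the values of the other labels, so one of them contains the request. □

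**The sequence.** A *phase* of level $i$ is the union of $R$ windows that differ only in the copy index of $g_i$. For $i<L$ it lies in one window of level $i+1$. We can therefore order the days so that all windows and phases are intervals.

Let $V$ be the number of vertices and let $n_i$ be the number of requests of a window of level $i$. Go through the days in order. Whenever a window of level $i$ begins, list $\lfloor V/n_i\rfloor$ items at each of its requests. The buffer size is $k=LV$.

### 2.3 Analysis

Assume that the event of Lemma 4 holds, and take a schedule with buffer size $\alpha k$. View it as a walk in the graph, and add fewer than $P$ edges so that its length $\ell$ is a multiple of $P$. Give each traversed edge its displacement $\pm(1,v)\in\mathbb Z^{d+1}$, with $v=0$ for the edges at the root.

On level $i$, cut the walk into *pieces* of $P_i$ edges. Let $p_j$ be the displacement after $j$ edges of a piece. The piece is *straight* if $\|p_j-(j/P_i)p_{P_i}\|_2\le b_i$ for all multiples $j$ of $b_i$, and *crooked* otherwise.

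**Lemma 7.** *Some level $i$ has at most $\ell/(\rho P_i)$ crooked pieces.*

**Proof.** Let $E_i$ be the sum of $\|p_{P_i}\|_2^2/P_i$ over the pieces of level $i$. Define $E_{L+1}\le(d+1)\ell$ in the same way for single edges. A piece of level $i$ consists of $\rho$ pieces of level $i+1$, with displacements $\Delta_j$ and mean $\bar\Delta$. It contributes $\sum_j\|\Delta_j-\bar\Delta\|_2^2/b_i$ to $E_{i+1}-E_i$. For a crooked piece this is at least $b_i/\rho=P_i/\rho^2$, by Cauchy–Schwarz. Some level has $E_{i+1}-E_i\le(d+1)\ell/L=\ell/\rho^3$. □

Fix this level, and write $b,c,u$ for $b_i,c_i,u_i$. A window is *generic* if every coordinate of $X_0/c$ is at distance more than $4(s+2)/q$ from all fractions with denominator at most $s$. The share of other windows is at most $ds^2(8(s+2)+1)/q\le1/2$.

**Lemma 8.** *Fix a phase of level $i$.*

*(a) A subwalk of $b$ edges visits at most one of its requests.*

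*(b) If its windows are generic, then the requests of the phase visited by a straight piece lie on at most two segments.*

**Proof.** (a) Two such requests have the same height. The walk between them crosses no wall of a level $j\le i$, so they agree in $g_1,\dots,g_i$. The phase fixes the other labels and $X\bmod u$. As $b<u$, the requests are equal.

(b) The piece meets stops of at most two periods. Consider two requests in the same period, at stops $a\le a'$. The whole piece stays within $2b$ of a linear function in the maximum norm. So between the two visits it stays within $4b$ of the chord that joins them.

Since $4b<c$, this part of the walk avoids the root and the walls of all levels $j<i$. On level $i$ it crosses only the walls between the two stops. In particular, the requests belong to the same window and the same sheet. We use the walk to lift their coordinates to $X,X'\in\mathbb Z^d$. Then $X'-X\in u\mathbb Z^d$ and $\|X'-X\|_\infty\le(s+1)u$.

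If $a=a'$, the two requests have the same label $g_i$ and thus the same name. So $(X'-X)/u\equiv0\pmod p$, and the requests are equal.

Let $a<a'$. The chord has slope $\sigma=(X'-X)/((a'-a)u)$. The entries of $\sigma$ have denominator $a'-a\le s$ and absolute value at most $s+1$. Whenever the walk is at height $\tau c$ above stop $a$, its coordinates are within $4b(s+2)$ of $X+\tau c\sigma$. The window is generic, so all crossings of a wall at this height have the same reading $\lfloor X/c+\tau\sigma\rfloor\bmod p$. Repeated crossings therefore cancel. The upper label results from the lower one by applying each wall once.

The scratch of step $a$ is equal at both requests. By Lemma 5(b), the second differences of the vectors $\lfloor X/c+\tau\sigma\rfloor$, for $1\le\tau<h$, vanish modulo $p$. Their entries lie in $\{-1,0,1\}$, so they vanish. The common difference $v$ satisfies $\|v-\sigma\|_\infty<1/(h-2)\le1/s$. Hence $\sigma=v$ is integral, and Lemma 5(a) applies to all steps between the stops.

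Let the two requests have the names $\langle y,e\rangle$ and $\langle y',e'\rangle$. Comparing the registers $z_a$ and $z_{a'}$ gives
$$F_a(y,v)=\langle y,e\rangle,\qquad F_{a'}(y',v)=\langle y',e'\rangle .$$
So $v\equiv v_S\pmod p$ for a set $S$ containing $e$ and $e'$, and $v=v_S$ because $p>s+2$. The two requests lie on a common segment.

For three requests, the slope between the outer two is a strict convex combination of the other two slopes. All three lie in $\{0,1\}^d$, so they are equal. Thus all visited requests of the period lie on one segment. □

Now cut the walk into one *part* per phase of level $i$. A part starts when the first level-$i$ item of its phase enters the buffer. A request is *late* if it is not visited during the part of its phase. All items at late requests are in the buffer when the next part starts. So a phase has at most $2\alpha Ln_i$ late requests, out of $Rn_i$. Level $i$ has at most $s|U|T/P_i$ requests, and hence at most $\kappa T/(16P_i)$ late ones.

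We cover all sheets of generic windows, using Lemma 8 for the requests that are not late and one segment for each late request. There are at most $\Omega/R$ phases, and each cut between two parts adds at most two segments. By Lemma 7 the number of segments is at most
$$\frac{2\ell}{P_i}+\rho\cdot\frac{\ell}{\rho P_i}+\frac{2\Omega}R+\frac{\kappa T}{16P_i}\ \le\ \frac{3\ell}{P_i}+\frac{\kappa T}{8P_i}.$$
By Lemma 4 it is at least $\kappa T/(4P_i)$. Thus $\ell\ge\kappa T/24$, and the schedule costs at least $\ell-P\ge\kappa T/48$.

For the other direction take a cover of size $\kappa$. On each day, traverse the tracks of its sets, going from the root and back, and serve the items of the current windows on the way. By Lemma 6, each window is served by its last day. So at most $LV=k$ of the items listed so far are ever waiting. The cost is at most $2(P+1)\kappa\Omega\le4\kappa T$.

Finally, $L$, $\rho$, $p$ and the number of field elements in a label are polynomial in $m$ and $d$. This gives the running time and proves Lemma 3. □

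## 3 Resource Augmentation

From here on the costs are non-uniform.

**Theorem 9.** *For every $\epsilon\in(0,1]$ there are a $\gamma>0$ and a randomized polynomial-time algorithm that returns a schedule with buffer size at most $k+k/(\log k)^\gamma$ and expected cost at most $(1+\epsilon)\mathrm{Opt}_k$.*

**Corollary 10.** *For every $\epsilon>0$ there is a randomized polynomial-time algorithm that never uses extra space and has the following property. For every sequence and every $k_0$, its expected cost is at most $(1+\epsilon)\mathrm{Opt}_k$ for all but a fraction $O_\epsilon(\log\log k_0/(\log k_0)^\gamma)$ of the sizes $k\in[k_0,2k_0]$.*

**Proof.** Let $k_0$ be large. Given $k$, apply Theorem 9 with the largest parameter for which the enlarged buffer has size at most $k$. This parameter is at least $k-\Delta$, for an integer $\Delta=O(k_0/(\log k_0)^\gamma)$.

Englert and Westermann [10] showed that $\mathrm{Opt}_k\le O(\log k)\,\mathrm{Opt}_{4k}$ for non-uniform costs. So each residue class modulo $\Delta$ contains only $O_\epsilon(\log\log k_0)$ sizes $k\in[k_0,2k_0]$ with $\mathrm{Opt}_{k-\Delta}>(1+\epsilon)\mathrm{Opt}_k$. For all other sizes the ratio is at most $(1+\epsilon)^2$. Now rescale $\epsilon$. □

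We prove Theorem 9 with ratio $1+O(\epsilon)$. Let
$$\gamma=\epsilon/100,\qquad\delta=1/\lceil(\log k)^{2\gamma}\rceil,\qquad\theta=\delta^2 .$$
We may assume that $k$ is large in terms of $\epsilon$, since dynamic programming over buffer contents takes time $n^{O(k)}$. It then suffices to use $O(\delta k)$ extra space.

### 3.1 A packing formulation

A *block* is a set of items of one color that are consecutive within that color. The cost $w(\mathcal P)$ of a partition $\mathcal P$ into blocks is the sum of the costs of their colors. For an item $j$ in block $B$ let
$$\pi(j)=\max B-|\{i\in B:i>j\}| .$$
Item $j$ is *counted* at time $t$ if $j\le t<\pi(j)$, and it is *open* at time $t$ if $j\le t<\max B$. The *load* at time $t$ is the number of counted items. Splitting a block does not increase $\pi$. The load of a single block is a unimodal function of $t$.

**Lemma 11.** *A schedule with buffer size $k$ gives a partition with load at most $k-1$ and no larger cost, and conversely.*

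**Proof.** We may assume that a schedule serves each color in input order. Take its runs as blocks. Then item $j$ has position at least $\pi(j)-k+1$. So the items in the first $t-k+1$ positions have $\pi(j)\le t$, and the load at time $t$ is at most $k-1$.

Conversely, serve the blocks in order of $r(B)=\max B-|B|$. At least $r(B)-k+1$ items have $\pi(j)\le r(B)$, and all of them lie in earlier blocks. So an item $j\in B$ gets position at least $\pi(j)-k+1\ge j-k+1$. □

**Lemma 12.** *One can delete items in polynomial time so that the following holds for some $M=\Theta(k/\delta)$.*

*(a) A schedule for either sequence with buffer size $k'\le2k$ gives a schedule for the other with buffer size $k'+\delta k$ and no larger cost.*

*(b) Every partition of the new sequence with load at most $5k$ has blocks of size at most $M$, and at most $M$ open items at any time.*

**Proof.** An interval of the input is *dense* for color $c$ if it has at least $3k$ items of color $c$ and at most $\delta k$ other items. Scan from left to right. Whenever a dense interval starts, select the longest one and continue behind it. In each selected interval delete all items of color $c$ except the first $3k$.

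(a) The given schedule has color $c$ at some moment while these first $3k$ items arrive. Postpone its later changes within the interval to the end of the interval. This takes at most $\delta k$ extra space. Afterwards the buffer holds a subset of what it holds in the given schedule.

(b) Consider an interval $J$ with at most $5k$ items not of color $c$. A selected interval for $c$ has exactly $\lfloor\delta k\rfloor$ other items, unless it ends the input. So $J$ meets $O(1/\delta)$ selected intervals for $c$ and $O(1)$ for other colors. Each has at most $3k$ items of color $c$. Between selected intervals, any $3k$ items of color $c$ enclose more than $\delta k$ other items. Hence $J$ has $O(k/\delta)$ items of color $c$.

In a block of load at most $5k$, at most $5k$ items of other colors arrive between its $(5k+1)$-th item and its end. So blocks have size $O(k/\delta)$. In the schedule of Lemma 11, the first $t-5k$ positions hold all but $5k$ of the first $t$ items. They meet at most one block that ends after $t$. This bounds the number of open items. □

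We work with the new sequence from now on. It has a partition $\mathcal P^*$ with cost at most $\mathrm{Opt}_k$ and load at most $k-1+\delta k$. We also compute a partition $\mathcal R$ with cost $O(\mathrm{Opt}_k)$ and load at most $5k$. For this we apply the algorithm for trees in [4] to a star with edge lengths $w_c$, which changes costs by a factor of at most 2.

We will reduce to the following problem. There are at most $n$ *jobs*. Job $g$ has a start time $s_g$, an *escape cost* $f_g$, and an acyclic graph with a source and a sink. Every arc has a cost and a unimodal load function $F:[n]\to\mathbb Z_{\ge0}$ that vanishes before $s_g$.

A *selection* chooses for each job a path from the source. If the path stops before the sink, the job *escapes* and pays $f_g$ in addition. The load of the selection is the sum of the functions on its arcs. Its *commitment* at time $t$ is the sum of $\max_{t'\ge t}F(t')$ over the chosen arcs of the jobs with $s_g\le t$.

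**Lemma 13.** *Let $n$ be large, $(\log n)^{-1/16}\le\delta\le1/10$ and $k'\le3k/2$, and let each graph have $\mathrm{polylog}\,n$ arcs. Suppose that some selection without escapes has cost $C$, load at most $k'$ and commitment at most $k(\log n)^{1/4}$. Then, for every constant $c$, one can find in randomized polynomial time a selection with load at most $k'+O(\delta k)$ and expected cost at most $C+\sum_gf_g/(\log n)^c$.*

The proof is in Section 4. To apply the lemma, we must cut the colors into almost independent groups of small commitment.

### 3.2 Cutting the colors into groups

When we discuss a single color, we write $w$ for its cost and refer to its items by their ranks $1,2,\dots$ within the color. Rank $j$ arrives at time $\tau_j$.

For every rank $u$ that ends a block of $\mathcal R$, and every power of two $z$ such that rank $u+z$ exists, create a *task* with size $z$, interval $[\tau_u,\tau_{u+z})$ and profit $2w$. Solve the LP that takes a fraction $x\in[0,1]$ of each task and maximizes the profit, subject to a total size of at most $M/\epsilon$ at each time.

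Let $Y_t\ge0$ be optimal dual prices, and let $Y(a,b)$ be their sum over $[\tau_a,\tau_b)$. By complementary slackness, tasks with $zY(u,u+z)<2w$ have $x=1$, and tasks with $zY(u,u+z)>2w$ have $x=0$. For fixed $u$, this quantity at least doubles when $z$ doubles. Complementary slackness therefore also gives
$$\frac M\epsilon\sum_tY_t=\sum_{\text{tasks}}x\,z\,Y(u,u+z)\le4w(\mathcal R).\tag{1}$$

Let $e(j)$ be the smallest positive integer $x<j$ with $xY(j-x,j)\ge w$, and let $e(j)=j$ if there is none. Note that $e(j+1)\le e(j)+1$. Put
$$\varphi(j)=\sum_{i\le j}\frac1{e(i)},\qquad\Lambda=\frac2\epsilon\Bigl(1+\ln\frac4\theta\Bigr),$$
and choose $\xi\in[0,\Lambda)$ uniformly. We place a *break* after rank $j$ if $(\varphi(j-1),\varphi(j)]$ meets $\xi+\Lambda\mathbb Z$. We also place a *forced* break there if $e(j+1)=1$. The breaks cut the color into *groups*. An item is *announced* at time $t$ if it has not arrived, but the first item of its group has.

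**Lemma 14.** *At most $\Phi=16\exp(\Lambda)M/\epsilon$ items are announced at any time.*

**Proof.** Let $Q=\exp(\Lambda)$. Suppose that the $y$ ranks from $j$ on lie in one group. Then $\sum_{i=0}^{y-2}1/(e(j)+i)<\Lambda$, so $y\le Qe(j)$.

Consider a color whose last arrived rank is $i$ and which has $y\ge1$ announced items. Let $z$ be the largest power of two that is at most $\max\{1,y/(4Q)\}$, so $y\le8Qz$. Then $e(i+1)>z$ and $e(i+z)>z$. For $z=1$ this holds because no break is forced, and otherwise it follows from the first paragraph. Hence $i\ge z$ and $zY(i+1-z,i+z)<2w$.

Let $u\le i$ be the last rank that ends a block of $\mathcal R$, or $u=0$ if there is none. If $i-u\ge z$, then the color has at least $z$ open items in $\mathcal R$. Otherwise the task $(u,z)$ contains the current time and is fully packed. So the values $z$ of all colors sum to at most $M+M/\epsilon$. □

**Lemma 15.** *There is a refinement $\mathcal P$ of $\mathcal P^*$, of expected cost $(1+O(\epsilon))\mathrm{Opt}_k$, with the following property. If a block $(a,b]$ has a break after $\ell$, with $a<\ell<b$, then the $3(\ell-a)/\theta$ ranks after $\ell$ lie in the block and in a single group. Moreover, the partition into groups has expected cost $O(\log n)\mathrm{Opt}_k$.*

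**Proof.** Let a block pay $Y_t$ for each item that is open at time $t$. By (1), the blocks of $\mathcal P^*$ pay at most $4\epsilon w(\mathcal R)$ in total. From each block repeatedly split off the longest prefix that pays less than $w$ as a block of its own. Every split can be charged to a payment of at least $w$ by the original block, on disjoint time intervals. So the cost grows by $O(\epsilon)\mathrm{Opt}_k$.

Let $(a,b]$ be one of the resulting blocks and let $j\in(a,b]$. For $x\le(j-a)/2$ the block pays at least $xY(j-x,j)$. Hence
$$e(j)>(j-a)/2.\tag{2}$$
So the block has no forced break inside, and it has $O(\log n)$ breaks in expectation. This proves the last claim.

For two breaks $\ell<\ell'$ inside the block, (2) gives
$$\Lambda-1<\varphi(\ell')-\varphi(\ell)\le2\ln\frac{\ell'-a}{\ell-a},$$
so $\ell'-a\ge4(\ell-a)/\theta$. Split the block at its last break $\ell$ if $\ell-a>\theta(b-a)/4$. This ensures the stated property. By (2), the split has probability at most $(2/\Lambda)(1+\ln(4/\theta))=\epsilon$. □

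### 3.3 Proof of Theorem 9

Let $\eta=\delta k/\Phi$. Note that $\Phi/k=O_\epsilon(\delta^{-5/\epsilon})=O_\epsilon((\log k)^{1/10})$.

Each group $(\ell_0,\ell]$ becomes a job that starts when its first item arrives. Its *candidates* are $\ell$ and the ranks $\ell-\lfloor(1+\eta)^i\rfloor$, for $i\ge0$, that lie in the group. The vertices are the source $\ell_0$ and the candidates, and the sink is $\ell$. There are two kinds of arcs.

- For vertices $a<b$, a *block arc* from $a$ to $b$ has cost $w$ and the load of the block $(a,b]$.
- A *tail arc* from $a$ to $\ell$ has cost 0 and leaves the *tail* $T=(a,\ell]$ to a later block. It exists if the next group of the color has at least $|T|/\theta$ items. It counts each item of $T$ from its arrival until the arrival of rank $\ell+|T|/\theta$. At that moment the tail *expires*.

To escape means to end a block at every remaining candidate, so we let $f_g$ be $w$ times the number of candidates. By Lemma 15, the expectation of $\sum_gf_g$ is at most $\mathrm{polylog}(n)\,\mathrm{Opt}_k$.

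**There is a good selection.** Move each block end of $\mathcal P$ back to the nearest candidate of its group, and drop it if there is none. Use a tail arc if the group then has no block end at $\ell$. Moving block ends at most doubles the tail, so by Lemma 15 this arc exists and the tail expires by the end of the block of $\mathcal P$ that crosses $\ell$. The cost is at most $w(\mathcal P)$. The load can exceed that of $\mathcal P$ for two reasons.

First, items are displaced to a later arc. Let $a$ be the last of the block ends that move to a given vertex. Together they displace at most $\eta(\ell-a)$ items. As long as these are counted, each of the $\ell-a$ ranks after $a$ in the group is announced, or is open in $\mathcal P$. A group has only one such set of counted items at a time. So displaced items add at most $\eta(\Phi+M)=O(\delta k)$.

Second, a tail item $j$ of a block $B\in\mathcal P$ may be counted at a time $t$ with $\pi(j)\le t<\max B$. Such a block ends within $M$ steps after $t$. So these blocks have at most $2M$ items in total. By Lemma 15, at most a fraction $\theta$ of them precede a break inside their block. This adds $2\theta M=O(\delta k)$.

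The load is thus $k-1+O(\delta k)$. The commitment is at most the load plus $\Phi$, which is less than $k(\log n)^{1/4}$. Lemma 13 now yields a selection with load $k-1+O(\delta k)$ and expected cost $(1+O(\epsilon))\mathrm{Opt}_k$.

**This selection gives a schedule.** Attach each tail to the next block of its color. This gives a partition of no larger cost. Its load can exceed the load of the selection only through escapes and expired tails.

In a block between consecutive vertices, the number of open items is at most $\eta$ times the number of announced items of its group. So escapes add at most $\eta\Phi=\delta k$.

Now take a block that ends after time $t$ and contains the tails $T_1,\dots,T_r$, from consecutive groups. Each $T_{i+1}$ is a whole group, so $|T_i|\le\theta|T_{i+1}|$. If $T_i$ is the last expired tail, then the expired tails have at most $2|T_i|$ items. This is at most $2\theta$ times the number of arrived items of the group after $T_i$.

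These arrived items either lie in an unexpired tail, or are open in a block created by a block arc or an escape. Over all colors there are at most $2k$ items of the first kind. There are at most $M$ of the second kind, by Lemma 12(b) applied to these blocks together with singletons. So expired tails add $2\theta(2k+M)=O(\delta k)$.

Lemmas 11 and 12(a) turn the partition into a schedule for the original sequence with buffer size $k+O(\delta k)$. □

## 4 Dynamic programming

In this section we prove Lemma 13. We call the selection in its hypothesis the *reference*, and we put $H=(\log n)^{1/4}$.

**Rounding the arcs.** Round the positive values of each load function up to the next number of the form $\lfloor(1+\delta)^i\rfloor$. This costs a factor $1+\delta$ in load and commitment. View a function $F$ as the sum of its *unit intervals* $\{t:F(t)\ge h\}=[t_1,t_2)$, for $h=1,2,\dots$ Each job now has $\mathrm{polylog}\,n$ distinct endpoints.

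Assign each endpoint $t>s_g$ of job $g$ to the smallest dyadic interval $v$ that contains $s_g$ and $t$, and give it weight $f_g$. For each $v$ choose a grid of $O(Z)$ points, where $Z$ is a large power of $\log n$. The grid contains the first time of the right half of $v$ and the first time after $v$. Its other points are weighted quantiles, so that each open gap holds at most a fraction $1/Z$ of the weight assigned to $v$.

Round all unit intervals outward to these grids, and call the resulting functions $\hat F$. Let $\Gamma(s)$ consist of $s$ and the grids of the dyadic intervals that contain $s$. It has $\mathrm{polylog}\,n$ points. If $s_g\le s$, then every rounded endpoint of job $g$ after time $s$ lies in $\Gamma(s)$.

The unit intervals of the reference have at most $4Hk$ endpoints assigned to $v$, by the bound on its commitment at the end of the left half of $v$. Let $D=O(\log n)$ be the number of dyadic levels. Call a gap *heavy* if it holds more than $\delta k/D$ of these endpoints. Each $v$ has at most $4HD/\delta$ heavy gaps.

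Change the reference so that every job with an endpoint in a heavy gap escapes at its source. This costs at most $\mathrm{polylog}(n)\sum_gf_g/Z$. For the other jobs, outward rounding adds at most $\delta k$ unit intervals at any time. So the reference now has rounded load at most $k''=(1+\delta)k'+\delta k\le2k$ and rounded commitment at most $3Hk$.

**The algorithm.** Let $G=\lceil k/H\rceil$. We define a decision process that treats the jobs in order of their start times, one arc at a time. It stores a multiset of intervals. Let $N(t)$ be the number of stored intervals that contain $t$.

> **Sampling process.** When job $g$ begins, remove the times before $s_g$ from all stored intervals and discard the empty ones. At each vertex other than the sink, either escape or take an arc.
>
> (i) An arc is allowed if at most $6Hk/G$ intervals are stored and $G\,N(t)+\hat F(t)\le k''+\delta k$ for all $t\ge s_g$.
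>
> (ii) After taking the arc, draw $\zeta\in[G]$ uniformly. Store the unit intervals of $\hat F$ at the heights $h\equiv\zeta\pmod G$.

The process stores $O(\sqrt{\log n})$ intervals, with endpoints in $\Gamma(s_g)$. So there are $2^{O(\sqrt{\log n}\log\log n)}$ states per vertex. Backward induction finds a policy of minimum expected cost in polynomial time.

We run this policy once. Meanwhile we record the sum $A(t)$ of the functions $\hat F$ of the arcs taken so far. A job is *unlucky* if, just before one of its arcs is taken,
$$(1-\delta)A(t)>G\,N(t)+\delta k\quad\text{for some }t\ge s_g .\tag{3}$$
At the end, we let all unlucky jobs escape at their sources and return the resulting selection.

**Load.** Fix a time $t$ and consider the last returned arc with $\hat F(t)>0$. When it was taken, (i) held and (3) failed. So the load at $t$ is at most
$$A(t)+\hat F(t)\le\frac{k''+2\delta k}{1-\delta}=k'+O(\delta k).$$

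**Cost.** If $G=1$, then $N=A$. In this case the reference is an allowed policy and no job is unlucky. So let $G\ge2$. Then $\delta^2k/G\ge\frac12(\log n)^{1/8}$.

An arc increases $N(t)$ by $\lfloor\hat F(t)/G\rfloor$ or $\lceil\hat F(t)/G\rceil$, with mean $\hat F(t)/G$. Consider the policy that follows the reference and escapes whenever the next arc is not allowed. Its stored intervals are among those obtained by sampling all earlier arcs of the reference. For the latter, the values $N(t)$ and the number of stored intervals are constants plus sums of independent Bernoulli variables. By Chernoff bounds and a union bound over $\Gamma(s_g)$ and the arcs of the job, job $g$ meets a forbidden arc with probability at most
$$\beta=\mathrm{polylog}(n)\cdot\exp\bigl(-\Omega((\log n)^{1/8})\bigr).$$
So the optimal policy has expected cost at most that of the reference plus $\beta\sum_gf_g$.

It remains to pay for the unlucky jobs. The increase $X$ of $N(t)$ is drawn after the arc has been chosen. It deviates from its mean by at most 1 and has variance at most $\hat F(t)/G$. Therefore
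$$\mathbb E\exp\bigl(\delta(\hat F(t)/G-X)\bigr)\le\exp\bigl(\delta^2\hat F(t)/G\bigr).$$
Hence $\exp\bigl(\delta((1-\delta)A(t)/G-N(t))\bigr)$ is a supermartingale under every policy, as long as the current job starts by time $t$. For a fixed $t$, inequality (3) thus ever holds with probability at most $\exp(-\delta^2k/G)$. For job $g$ only the times in $\Gamma(s_g)$ matter, so it is unlucky with probability at most $\beta$.

The total expected cost is at most $C+(2\beta+\mathrm{polylog}(n)/Z)\sum_gf_g$. This proves Lemma 13. □

## 5 Open problems

The main remaining question is whether there is a PTAS for every buffer size, even for uniform costs. Our states describe the load only up to an additive error of about $k/(\log k)^\gamma$. They cannot follow a solution that depends on the last few slots of the buffer.

Both the scheme and the reduction use randomness, and it would be good to remove it. We also do not know whether Theorem 1 holds for Euclidean metrics.
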